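\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\V{\mathcal{V}}
\newcommand\U{\mathcal{U}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Functorial families of summation formulas]
{Functorial families of summation formulas with no zero-free strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For large $n$ we construct matrices $\theta_p\in SU(n)$, one for each prime, such that the Euler products attached to all nontrivial irreducible representations of $SU(n)$, twisted by all Dirichlet characters, are entire and satisfy the functional equations predicted by Langlands, and yet the zero-free region of de la Vall\'ee Poussin is best possible for every one of them. The same method gives crystalline temperate distributions with multiplicative coefficients.
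\end{abstract}

\maketitle

\section{Introduction}

A temperate distribution $\alpha$ is called \emph{crystalline} if both $\alpha$ and its Fourier transform $\widehat\alpha$ have locally finite support. Such a distribution amounts to a summation formula, the model being that of Poisson. Lev and Olevskii \cite{LO15}, for measures, and Lev and Reti \cite{LR21a}, for distributions, proved that on the real line there is essentially no other example in which both supports are uniformly discrete. Without this condition there are many, see \cite{Gui59}, \cite{LO16}, \cite{Mey16}, \cite{RV19}, \cite{KS20}, \cite{KNS25}.

A summation formula is also a way of writing a functional equation for a Dirichlet series \cite{KM58}, and these rigidity theorems descend from Hamburger's characterization of the zeta function. There is an old hope, put forward in one form by Dyson \cite{Dys09}, that the rigidity of summation formulas will explain the Riemann hypothesis. A functional equation alone cannot do so \cite{DH36}. Neither can an Euler product alone \cite{Sei20}, \cite{BR22}. In fact, Diamond, Montgomery and Vorhauer \cite{DMV06} found a system of Beurling primes for which the classical zero-free region is best possible. Selberg's axioms \cite{Sel92} ask for both properties.

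The $L$-functions of arithmetic are expected to have far more structure than this, since they come in families closed under tensor operations. Let $G=SU(n)$. Suppose that we are given a matrix $\theta_p\in G$ for each prime $p$, and a Hermitian $n\times n$ matrix $\theta_\infty$ of trace zero. Let $\rho$ be an irreducible representation of $G$ of dimension $d$, and let $\chi$ be a primitive Dirichlet character of conductor $r\ge1$, parity $\kappa\in\{0,1\}$ and root number $\varepsilon(\chi)$. For $\Re s>1$ put
\begin{equation}\label{eq:L}
L(s,\rho,\chi)=\prod_p\det\big(1-\chi(p)\rho(\theta_p)p^{-s}\big)^{-1}
\end{equation}
and
\begin{equation}\label{eq:Lam}
\Lambda(s,\rho,\chi)=r^{ds/2}\prod_{j=1}^d\Gamma_\R(s+\kappa+i\mu_j)\cdot L(s,\rho,\chi),
\end{equation}
where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\mu_1,\dots,\mu_d$ are the eigenvalues of $\theta_\infty$ acting through the differential of $\rho$. The trivial representation gives the Dirichlet $L$-functions.

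If the matrices are the parameters of a Hecke--Maass cusp form for $SL_n(\Z)$, then Langlands \cite{Lan70} predicts a continuation and a functional equation for every function \eqref{eq:Lam}. This infinite system of conditions is very strong. It is the standard route to the Ramanujan and Sato--Tate conjectures, and over function fields tensor powers are central to Deligne's proof of the Riemann hypothesis \cite{Del74}. Booker \cite[Section 1.3]{Boo15} points out that the axiomatic theory has left this structure largely unused. One may ask whether it forces the Riemann hypothesis, or at least a zero-free strip. Our main result is that it gives no zero-free region wider than the classical one. We write $s=\sigma+it$.

\begin{thm}\label{thmA}
Let $n\ge15000$. There exist $\theta_\infty$ and $\theta_p\in SU(n)$ such that the following holds simultaneously for every nontrivial irreducible representation $\rho$ and every primitive Dirichlet character $\chi$.
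\begin{enumerate}
\item[(i)] The function $\Lambda(s,\rho,\chi)$ is entire and bounded in vertical strips, and
\[
\Lambda(s,\rho,\chi)=\varepsilon(\chi)^d\,\Lambda(1-s,\bar\rho,\bar\chi).
\]
\item[(ii)] The function $L(s,\rho,\chi)$ has no zeros with
\[
\sigma\ge1-\frac1{48\log(|t|+3)}.
\]
\item[(iii)] There is a constant $C(\rho,\chi)$ such that $L(s,\rho,\chi)$ has zeros $\beta+i\gamma$, with $\gamma$ arbitrarily large, for which
\[
\beta>1-\frac{C(\rho,\chi)}{\log\gamma}.
\]
\end{enumerate}
\end{thm}

The finite products of these functions and of Dirichlet $L$-functions thus form a subset of the Selberg class which is closed under Rankin--Selberg convolution, symmetric and exterior powers, and twisting, with the expected gamma factors, conductors and root numbers. By (i), (ii) and the usual Tauberian argument \cite[Appendix to Chapter I]{Ser68}, the $\theta_p$ obey the Sato--Tate law in every reduced residue class, and the functions \eqref{eq:L} satisfy Selberg's orthonormality relations. Nevertheless none of those with $\rho$ nontrivial has a zero-free strip. We are not aware of an earlier construction of such a family.

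The gamma factors can be changed. Another choice leads to summation formulas for the ordinary Fourier transform.

\begin{thm}\label{thmB}
Let $n\ge15000$ and let $M$ be sufficiently large. There exist $\theta_p\in SU(n)$ such that for every $\rho$ and $\chi$ as above, the function $L(s,\rho,\chi)=\sum a(l)l^{-s}$ is entire and satisfies {\rm(ii)} and {\rm(iii)}, and
\begin{equation}\label{eq:sum}
\sum_{l=1}^\infty a(l)\,\varphi(\lambda_l)=\sum_{l=1}^\infty\overline{a(l)}\,\widehat\varphi(\lambda_l),
\qquad \lambda_l=\frac{l^{1/d}}{\sqrt{Mr}},
\end{equation}
for every radial Schwartz function $\varphi$ on $\R^d$. If $d$ is odd, then $\sum a(l)(\delta_{\lambda_l}+\delta_{-\lambda_l})$ is a crystalline temperate distribution on $\R$.
\end{thm}

The proofs use one recent deep result, the zero-free half-plane for Dirichlet $L$-functions obtained in the preprints \cite{OAI26a}, \cite{OAI26b}. It is stated as Theorem~\ref{thm:qrh} below, and its role is discussed in Section~\ref{sec:rem}. Everything else that we use is classical.

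The guiding principle is that summation formulas with dense nodes are flexible. It appears in the work of Hecke \cite{Hec36} and of Kulikov, Nazarov and Sodin \cite{KNS25}. We choose the $\theta_p$ at random, with a small bias that depends continuously on a parameter. A fixed point theorem then finds a parameter for which all the functional equations hold exactly. The device which inserts the zeros is adapted from \cite{DMV06}, where a random choice of primes is used as well.

\section{Preliminaries}

In this section we fix the notation and collect the facts about primes and representations that will be needed.

\subsection{}
We put $\eta=1/48$ and $F^*(s)=\overline{F(1-\bar s)}$, and we write $\int_{(c)}$ for the integral upwards along the line $\Re z=c$. Until Section~\ref{sec:gamma} the integer $n\ge3$ is arbitrary. The letters $C,C_0,C_1$ denote positive constants that depend on $n$ only.

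\begin{thm}[\cite{OAI26a}, \cite{OAI26b}]\label{thm:qrh}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero in the half-plane $\sigma>11/12$.
\end{thm}

The first paper proves this with $7/8$ in place of $11/12=1-4\eta$. We need only the following consequence.

\begin{lem}\label{lem:primes}
Let $\psi$ be a Dirichlet character modulo $q$, not necessarily primitive. Put $e_\psi=1$ if $\psi$ is principal and $e_\psi=0$ otherwise. Then
\[
R(s,\psi):=\sum_p\frac{\psi(p)\log p}{p^{s}}-\frac{e_\psi}{s-1}
\]
extends holomorphically to $\sigma>1-3\eta$, where $|R(s,\psi)|\le C\log(q(|t|+2))$.
\end{lem}

\begin{proof}
This is clear for $\sigma\ge2$. Up to holomorphic terms of size $O(\log2q)$, which come from prime powers and from the primes dividing $q$, the sum is $-L'/L$ for the primitive character inducing $\psi$. For $1/2\le\sigma\le2$ the latter equals
\[
\frac{e_\psi}{s-1}-\sum_{|\gamma-t|\le1}\frac1{s-\beta-i\gamma}+O\big(\log(q(|t|+2))\big),
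\]
where the sum runs over $O(\log(q(|t|+2)))$ nontrivial zeros \cite[Chapters 15, 16]{Dav00}. By Theorem~\ref{thm:qrh}, each term has modulus at most $1/\eta$ when $\sigma>1-3\eta$.
\end{proof}

\subsection{}
Recall that a nontrivial irreducible representation $\rho$ of $G$ has dimension $d_\rho\ge n$, and that the characters $\tr\rho$ are orthonormal for the Haar probability measure. We also have
\begin{equation}\label{eq:witten}
\sum_\rho d_\rho^{-1}<\infty.
\end{equation}
Indeed, the irreducible representations are indexed by positive integers $a_1,\dots,a_{n-1}$. Weyl's dimension formula and the inequality of the means give
\[
d_\rho=\prod_{1\le i<j\le n}\frac{a_i+\dots+a_{j-1}}{j-i}\ge\prod_k a_k^{3/2},
\]
as one sees by keeping only the factors with $j-i\le2$.

\subsection{}
Let $\Xi$ be the set of pairs $\xi=(\rho,\chi)$ with $\rho$ nontrivial and irreducible and $\chi$ primitive. We always write $d$ for the dimension of $\rho$ and $r$ for the conductor of $\chi$, and we put $\bar\xi=(\bar\rho,\bar\chi)$ and $L_\xi(s)=L(s,\rho,\chi)$. A family of functions $(F_\xi)_{\xi\in\Xi}$ is called \emph{symmetric} if $F_{\bar\xi}(s)=\overline{F_\xi(\bar s)}$. The family $(L_\xi)$ is symmetric for any choice of the $\theta_p$.

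Let $m$ be a large number. All the statements below are made for $m$ sufficiently large in terms of $n$, and the constants $C$ do not depend on $m$. Define
\begin{equation}
Q_\xi=re^{md},\qquad H_\xi(s)=Q_\xi\,|s+2|.
\end{equation}
For $\sigma\ge0$ we have
\begin{equation}\label{eq:H}
\log H_\xi(s)\ge md,\qquad H_\xi(s+z)\le H_\xi(s)(1+|z|).
\end{equation}
There are at most $r$ characters of conductor $r$, so \eqref{eq:witten} gives
\begin{equation}\label{eq:count}
\sum_{\xi\in\Xi}d\,Q_\xi^{-3}\le C,\qquad \#\{\xi:Q_\xi\le y\}\le Cy^3.
\end{equation}

\section{Inserting the zeros}

In this section we construct the functions $B_\xi$ which will carry the zeros of $L_\xi$. Let
\[
\Omega=\{s:\sigma\ge1-\eta/\log(|t|+3)\}.
\]
This region lies in the half-plane $\sigma>1-\eta$. If $F$ is integrable on the line $\Re z=1+\eta$, we put
\[
\check F(y)=\frac1{2\pi i}\int_{(1+\eta)}F(z)\,y^{z-1}\,dz,\qquad y\ge1.
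\]

\begin{lem}\label{lem:B}
There is a symmetric family $(B_\xi)$ of holomorphic functions in $\sigma>0$ with the following properties.
\begin{enumerate}
\item[(a)] $|B_\xi(s)|\le C|s+2|^{10}$ for $\sigma>0$, and $|B_\xi-1|\le1/2$ in $\Omega$.
\item[(b)] There are numbers $t_j\to+\infty$ such that $B_\xi(1+it_j+3z/\log t_j)$ converges, locally uniformly in $z$, to a nonconstant entire function which has a zero.
\item[(c)] The function $F=-B_\xi'/B_\xi$ satisfies
\begin{equation}\label{eq:adm1}
\int_{(1+\eta)}|F(z)|\log|z+2|\,|dz|\le CQ_\xi^{-4},\qquad |\check F(y)|\le CQ_\xi^{-4},
\end{equation}
\begin{equation}\label{eq:adm2}
\frac1{2\pi i}\int_{(1+\eta)}\frac{F(z)}{s-z}\,dz=F(s),\qquad\sigma>1+\eta.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The entire function $\Phi(z)=\big(\int_1^2e^{-zu}du\big)^3$ satisfies
\begin{equation}\label{eq:Phi}
|\Phi(z)|+|\Phi'(z)|\le C(e^{-3\Re z}+e^{-6\Re z})(1+|z|)^{-3}.
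\end{equation}
For each nonzero integer $j$ put $x_j=2^{|j|}$ and $t_j=\operatorname{sign}(j)e^{3x_j}$, and define
\[
B_\xi=\prod_{j\ne0}b_j,\qquad b_j(s)=1-Q^{-4}\,\Phi\big(x_j(s-1-it_j)\big),\qquad Q=Q_\xi.
\]
By \eqref{eq:Phi},
\begin{equation}\label{eq:bj}
|b_j(s)-1|\le CQ^{-4}\,e^{6x_j\max(1-\sigma,0)}(1+|t-t_j|)^{-3}.
\end{equation}

Let $\sigma>0$. If $|t_j|\ge2|t|$, then \eqref{eq:bj} is at most $CQ^{-4}e^{-3x_j}$. Hence the product converges locally uniformly, and it defines a symmetric family. For the remaining $j$ we have $3x_j<\log(2|t|)$, so the sum of these $x_j$, if there are any, is at most $\frac43\log(2|t|)$. Since $|b_j|\le e^{7x_j}$, the first bound in (a) follows. If $s\in\Omega$, then for these $j$ the exponential in \eqref{eq:bj} is bounded. Therefore $\sum_j|b_j(s)-1|\le CQ^{-4}$, which gives the second bound.

Next let $s=1+it_j+z/x_j$, where $z$ is bounded and $j\to+\infty$. By \eqref{eq:bj}, the factors $b_k(s)$ with $|k|\le j$, $k\ne j$, are $1+O(t_j^{-3})$, and those with $|k|>j$ are $1+O(e^{-3x_k})$. So $B_\xi(s)\to1-Q^{-4}\Phi(z)$. This function has a zero on the negative real axis, since $\Phi(0)=1$ and $\Phi(z)\to+\infty$ as $z\to-\infty$. This proves (b).

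Finally, $F$ is the sum of the functions $F_j=-b_j'/b_j$. For $\Re z\ge1-1/x_j$ we have $|b_j(z)|\ge1/2$, and hence
\begin{equation}\label{eq:Fj}
|F_j(z)|\le CQ^{-4}\,x_j\,e^{-3x_j(\Re z-1)}(1+x_j|\Im z-t_j|)^{-3}.
\end{equation}
The contribution of $F_j$ to the integral in \eqref{eq:adm1} is thus at most $CQ^{-4}x_je^{-3\eta x_j}$, which is summable. Moving the line of integration to the right gives \eqref{eq:adm2} for each $F_j$, and so for $F$. It also shows that $\check F_j(y)=0$ if $x_j>\log y$. If $x_j\le\log y$, we move the line to $\Re z=1-1/x_j$ and get $|\check F_j(y)|\le CQ^{-4}\exp(-x_j^{-1}\log y)$. The sum over these $j$ is at most $CQ^{-4}$, because the $x_j$ grow geometrically.
\end{proof}

\section{Choice of the local factors}

Let $\V$ be the set of symmetric families $V=(V_\xi)$ of holomorphic functions in $\sigma>1$ such that $|V_\xi|\le H_\xi^{-4}$. We give it the topology of locally uniform convergence in each coordinate. For $V\in\V$ put
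\[
W_\xi(s)=\int_0^\infty V_\xi(s+u)\,du,
\]
so that $W_\xi'=-V_\xi$. The aim of this section is to choose the matrices $\theta_p$ so that $L_\xi$ is $B_\xi e^{W_\xi}$ times a function that is well behaved in a larger half-plane.

\begin{thm}\label{thm:D}
There are continuous maps $\theta_p:\V\to G$ with the following property. For every $V\in\V$ and $\xi\in\Xi$, if $L_\xi$ is formed with the matrices $\theta_p(V)$, then
\begin{equation}\label{eq:D}
D_\xi:=L_\xi\,e^{-W_\xi}/B_\xi
\end{equation}
extends holomorphically to $\sigma>1-2\eta$, where it satisfies $H_\xi^{-1}\le|D_\xi|\le H_\xi$.
\end{thm}

\subsection{}
We first define the distribution that $\theta_p$ should imitate. Moving the line of integration towards $\Re z=1$, we see that
\begin{equation}\label{eq:lip}
|\check V_\xi(y)|+y\,\Big|\frac{d}{dy}\check V_\xi(y)\Big|\le CQ_\xi^{-4}.
\end{equation}
It follows that $V_\xi$ satisfies \eqref{eq:adm1}, and it satisfies \eqref{eq:adm2} by Cauchy's formula. By Lemma~\ref{lem:B} the same is true of $F_\xi:=V_\xi-B_\xi'/B_\xi$. For each prime $p$ define
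\begin{equation}\label{eq:cf}
c_\rho(p)=\sum_\chi\check F_{(\rho,\chi)}(p)\,\bar\chi(p),\qquad
f_p(g)=\sum_{\rho}c_\rho(p)\,\overline{\tr\rho(g)},\quad g\in G,
\end{equation}
where $\chi$ runs over the primitive characters and $\rho$ over the nontrivial irreducible representations. By \eqref{eq:count} and \eqref{eq:adm1}, the double series converges uniformly in $g$ and $V$, and $|f_p|\le Ce^{-m}\le1/2$. The function $f_p$ is real, by symmetry, and it depends continuously on $V$, by dominated convergence. Thus $1+f_p$ is a probability density on $G$. The mean of $\tr\rho$ with respect to this density is $c_\rho(p)$, and $|c_\rho(p)|\le\|f_p\|_\infty$.

\begin{lem}\label{lem:mean}
The function
\[
Y_\xi(s)=\sum_pc_\rho(p)\chi(p)p^{-s}-W_\xi(s)-\log B_\xi(s)
\]
extends holomorphically to $\sigma>1-2\eta$, where $|Y_\xi|\le C+Ce^{-m}\log H_\xi$.
\end{lem}

\begin{proof}
Here $\log B_\xi$ is the principal branch in $\sigma>1$. For $\sigma>1+\eta$, absolute convergence gives
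\[
\sum_p\frac{c_\rho(p)\chi(p)\log p}{p^s}
=\sum_{\psi}\frac1{2\pi i}\int_{(1+\eta)}F_{(\rho,\psi)}(z)\sum_p\frac{\chi(p)\bar\psi(p)\log p}{p^{s+1-z}}\,dz,
\]
where $\psi$ runs over the primitive characters. If $\psi$ has conductor $q$, then $\chi\bar\psi$ is a character modulo $rq$, and it is principal only when $\psi=\chi$. We apply Lemma~\ref{lem:primes} to the inner sum. By \eqref{eq:adm2} the polar term contributes $F_\xi(s)$, so
\[
-Y_\xi'(s)=\sum_\psi\frac1{2\pi i}\int_{(1+\eta)}F_{(\rho,\psi)}(z)\,R(s+1-z,\chi\bar\psi)\,dz.
\]
By \eqref{eq:adm1}, the right hand side is holomorphic for $\sigma>1-2\eta$ and is bounded there by
\[
C\sum_\psi Q_{(\rho,\psi)}^{-4}\log\big(rq(|t|+2)\big)\le Ce^{-m}\log H_\xi(s).
\]
Since $|Y_\xi|\le C$ for $\sigma\ge2$, the lemma follows by integration along horizontal segments.
\end{proof}

\subsection{}
We now sample from the densities $1+f_p$. A single random experiment has to serve all $V\in\V$, and its outcome has to be continuous in $V$.

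\begin{lem}\label{lem:random}
There are continuous maps $\theta_p:\V\to G$ such that for every $V$ and $\xi$ the function
\[
S_\xi(s)=\sum_p\big(\tr\rho(\theta_p(V))-c_\rho(p)\big)\chi(p)p^{-s}
\]
extends holomorphically to $\sigma>11/12$, where $|S_\xi|\le Cd+C(\log H_\xi)^{5/6}$.
\end{lem}

\begin{proof}
For each prime take $g_p,g_p'\in G$ distributed by Haar measure and $u_p$ uniformly distributed in $[0,1]$, all independent. Put
\[
w_p(V)=u_p-\tfrac12-f_p(g_p).
\]
Let $\vartheta_p(V)=g_p$ if $w_p(V)\le0$, and $\vartheta_p(V)=g_p'$ otherwise. The first case contributes the density $\frac12+f_p$ to the law of $\vartheta_p(V)$, and the second case contributes $\frac12$. So for fixed $V$ the matrices $\vartheta_p(V)$ are independent, with densities $1+f_p$.

To make them continuous, choose a path $\omega_p:\R\to G$ which equals $g_p$ on $(-\infty,0]$ and $g_p'$ on $[1/p,\infty)$, and define
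\[
\theta_p(V)=\omega_p(w_p(V)).
\]
We will show that these maps have the required property on an event of positive probability.

Let $N\ge2$ be a power of $2$, and put $h=N^{-1/8}$. For each $\xi$ with $Q_\xi\le1/h$ and each point $y=N(1+kh)$ of $[N,2N]$, $k\in\Z$, round the number $Q_\xi^4\check V_\xi(y)$ to the lattice $h\Z+ih\Z$. By \eqref{eq:count} and \eqref{eq:lip}, the results divide $\V$ into at most $\exp(CN^{1/2}\log N)$ classes. Fix a representative $V^0$ in each class, and let $c_\rho^0$, $f_p^0$ be the corresponding quantities \eqref{eq:cf}. If $V$ is in the class of $V^0$, then \eqref{eq:lip} gives $|\check V_\xi-\check V^0_\xi|\le ChQ_\xi^{-3}$ on $[N,2N]$, for all $\xi$. Hence
\begin{equation}\label{eq:net}
|c_\rho(p)-c_\rho^0(p)|\le\|f_p-f_p^0\|_\infty\le C_0h,\qquad N\le p<2N.
\end{equation}
Call a prime $p\in[N,2N)$ \emph{doubtful} for $V^0$ if $|w_p(V^0)|\le(C_0+1)h$. If $p$ is not doubtful, then $w_p(V)$ has the sign of $w_p(V^0)$ and has modulus greater than $1/p$, so $\theta_p(V)=\vartheta_p(V^0)$.

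Consider the following conditions on each representative $V^0$. First, there are at most $(2C_0+3)N^{7/8}$ doubtful primes. Second,
\begin{equation}\label{eq:hoef}
\Big|\sum_{N\le p<2N}\big(\tr\rho(\vartheta_p(V^0))-c^0_\rho(p)\big)\chi(p)(p/N)^{-s}\Big|\le dN^{7/8}
\end{equation}
for all $\xi$ and all $s\in N^{-1}(\Z+i\Z)$ with $0\le\sigma\le3$ and $\log H_\xi(s)\le N^{1/2}+1$. By \eqref{eq:count}, these are at most $\exp(CN^{1/2}\log N)$ conditions in total. A given prime is doubtful with probability at most $2(C_0+1)h$, and the terms in \eqref{eq:hoef} are independent, have mean zero and are bounded by $2d$. By Hoeffding's inequality, each condition fails with probability at most $4\exp(-N^{3/4}/16)$. So there is $N_0$, depending on $n$ only, such that with probability at least $2/3$ all the conditions hold for all $N\ge N_0$.

For the small primes we use the random variables
\[
Z_\rho=\sum_p\big(|\tr\rho(g_p)|+|\tr\rho(g_p')|+1\big)\,p^{-13/12}.
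\]
Their second moments are bounded, by Minkowski's inequality. By Chebyshev's inequality and \eqref{eq:witten}, there is $C_1$ such that with probability at least $2/3$ we have $Z_\rho\le C_1d_\rho^{1/2}$ for all $\rho$. Fix an outcome for which both events occur.

Now let $V$ and $\xi$ be arbitrary. The required estimate is trivial for $\sigma\ge2$, so let $11/12<\sigma\le2$ and write $H=H_\xi(s)$. We sum the series $S_\xi$ over the blocks $N\le p<2N$. Suppose that $N\ge\max(N_0,\log^2H)$. In \eqref{eq:hoef}, passing from $\vartheta_p(V^0)$, $c_\rho^0(p)$ to $\theta_p(V)$, $c_\rho(p)$ changes the sum by at most $CdN^{7/8}$. Passing from the nearest lattice point to $s$ changes it by at most $Cd$. The block therefore contributes at most $CdN^{7/8-\sigma}\le CdN^{-1/24}$. In particular the sum over blocks converges locally uniformly, which gives the continuation.

The blocks with $N<N_0$ contribute at most $Cd$. In a block with $N_0\le N<\log^2H$, the doubtful primes contribute at most $CdN^{-1/24}$. For every other prime in these blocks, $\theta_p(V)$ is $g_p$ or $g_p'$. The total contribution of such primes is at most
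\[
(2\log^2H)^{1/6}Z_\rho\le C(\log H)^{1/3}d^{1/2}\le C(\log H)^{5/6},
\]
where we have used \eqref{eq:H}.
\end{proof}

\subsection{}
It remains to combine the two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
For $\sigma>1$ we have
\[
\log D_\xi(s)=Y_\xi(s)+S_\xi(s)+\sum_p\sum_{k\ge2}\frac{\chi(p)^k\tr\rho(\theta_p^k)}{k\,p^{ks}}.
\]
The last sum is holomorphic and bounded by $Cd$ for $\sigma>11/12$. Hence $\log D_\xi$ extends to $\sigma>1-2\eta$, where
\[
|\log D_\xi|\le C\big(d+(\log H_\xi)^{5/6}+e^{-m}\log H_\xi\big)\le Cm^{-1/6}\log H_\xi
\]
by \eqref{eq:H}. For large $m$ this is at most $\log H_\xi$.
\end{proof}

\section{Solving the functional equations}

In this section we solve a general system of functional equations. Both theorems of the introduction will follow from the next result.

\begin{thm}\label{thm:main}
Let $(X_\xi)$ be a symmetric family of holomorphic functions in the strip $1/4<\sigma<3/4$, each of polynomial growth in $t$. Suppose that $X_\xi X_\xi^*=1$ and that
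\begin{equation}\label{eq:X}
|X_\xi(s)|\le H_\xi(s)^{-600},\qquad 2/3<\sigma<3/4.
\end{equation}
Then there exist $\theta_p\in G$ such that each $L_\xi$ extends holomorphically to $\sigma>0.3$, has polynomial growth in $t$ there, satisfies
\begin{equation}\label{eq:FE}
L_\xi=X_\xi L_\xi^*,\qquad 0.3<\sigma<0.7,
\end{equation}
and has properties {\rm(ii)} and {\rm(iii)} of Theorem~\ref{thmA}.
\end{thm}

Any function of the form $K+XK^*$ solves \eqref{eq:FE}. We will build such a function from $D_\xi$, and then choose $V$ so that it coincides with $L_\xi$. The index $\xi$ is omitted when there is no risk of confusion.

\subsection{}
Let $V\in\V$, and let $D$ be given by Theorem~\ref{thm:D}. We approximate $D$ by a function that continues further to the left, using the smoothing familiar from approximate functional equations:
\begin{equation}
A(s)=\frac1{2\pi i}\int_{(1)}D(s+z)\,\big(Q(s+2)\big)^{528z}\,e^{z^2}\,\frac{dz}z,\qquad\sigma>0.
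\end{equation}
The power is defined by the principal logarithm, so its modulus is at most $H(s)^{528\Re z}e^{C|\Im z|}$. Also $|D(s+z)|\le H(s)(1+|z|)$ by \eqref{eq:H}. Hence $A$ is holomorphic and
\begin{equation}\label{eq:A1}
|A|\le CH^{529},\qquad\sigma>0.
\end{equation}
If $\sigma>1-\eta$, we may move the line of integration to $\Re z=-\eta$. The residue at $z=0$ is $D(s)$, and $528\eta=11$, so
\begin{equation}\label{eq:A2}
|A-D|\le CH^{-10},\qquad\sigma>1-\eta.
\end{equation}

\subsection{}
The term $XK^*$ will be treated as a second unknown. Let $\U$ be the set of symmetric families $U=(U_\xi)$ of holomorphic functions in $2/3<\sigma<3/4$ such that $|U_\xi|\le H_\xi^{-12}$, with the same kind of topology as $\V$. We split $U$ into two parts by means of the integrals
\[
U^\pm(s)=\frac1{2\pi i}\int_{(c^\pm)}\frac{U(z)\,dz}{(s-z)(1+s-z)^{10}},\qquad c^+=0.68,\quad c^-=0.74.
\]
The function $U^+$ is holomorphic for $\sigma>0.68$, and $U^-$ for $0<\sigma<0.74$. The residue theorem gives
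\begin{equation}\label{eq:jump}
U^+-U^-=U,\qquad0.68<\sigma<0.74.
\end{equation}
From the inequality $1+|s|\le(1+|s-z|)(1+|z|)$ we obtain
\begin{equation}\label{eq:Upm}
|U^+|\le CH^{-10}\ \text{ for }\sigma\ge0.7,\qquad |U^-|\le CH^{-10}\ \text{ for }0<\sigma\le0.7.
\end{equation}

\subsection{}
We can now set up the fixed point problem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $(V,U)\in\V\times\U$, define for each $\xi$
\begin{equation}\label{eq:KE}
K=BA+U^-,\qquad E=\frac{A-D+U^+/B}{D},
\end{equation}
and
\begin{equation}\label{eq:map}
\widetilde V=-\frac{E'}{1+E},\qquad\widetilde U=XK^*.
\end{equation}
We claim that $(\widetilde V,\widetilde U)\in\V\times\U$. All the operations involved preserve symmetric families, so only the bounds need to be checked.

The function $K$ is holomorphic for $0<\sigma<0.74$. By Lemma~\ref{lem:B}(a), \eqref{eq:A1} and \eqref{eq:Upm},
\begin{equation}\label{eq:K}
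|K|\le CH^{539},\qquad0<\sigma\le0.7.
\end{equation}
Together with \eqref{eq:X} this gives $|\widetilde U|\le CH^{-61}\le H^{-12}$ for $2/3<\sigma<3/4$. By Theorem~\ref{thm:D}, Lemma~\ref{lem:B}(a), \eqref{eq:A2} and \eqref{eq:Upm}, the function $E$ is holomorphic in a neighborhood of $\Omega$, and
\begin{equation}\label{eq:E}
|E|\le CH^{-9}\le1/2\quad\text{in }\Omega.
\end{equation}
If $\sigma>1$, then $\Omega$ contains the disk with center $s$ and radius $\eta/\log(|t|+4)$. Cauchy's estimate gives $|E'(s)|\le CH(s)^{-8}$, and so $|\widetilde V|\le H^{-4}$. This proves the claim.

The map $(V,U)\mapsto(\widetilde V,\widetilde U)$ is continuous. Indeed, each $\theta_p$ is continuous in $V$, and the Euler product converges uniformly in $V$ on compact subsets of $\sigma>1$. So $D$, as a function in $\sigma>1$, depends continuously on $V$. The same then holds for $A$, $U^\pm$, $K$ and $E$, by dominated convergence. The set $\V\times\U$ is a nonempty convex subset of a countable product of Fr\'echet spaces, and it is compact by Montel's theorem. By the Schauder--Tychonoff theorem the map has a fixed point $(V,U)$. We take $\theta_p=\theta_p(V)$.

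In $\sigma>1$ the functions $W$ and $\log(1+E)$ now have the same derivative, and both tend to zero as $\sigma\to+\infty$. Hence $e^W=1+E$, and \eqref{eq:D} becomes
\begin{equation}\label{eq:L1}
L=BD(1+E)=BA+U^+.
\end{equation}
The last expression continues $L$ to $\sigma>0.68$. By \eqref{eq:jump} and the equality $U=XK^*$, in the strip $0.68<\sigma<0.74$ we have
\begin{equation}\label{eq:L2}
L=K+XK^*.
\end{equation}
The right hand side is holomorphic for $0.26<\sigma<0.74$, so it continues $L$ further. Since $XX^*=1$, we get \eqref{eq:FE}. The polynomial growth follows from \eqref{eq:L1} for $\sigma\ge0.7$, and from \eqref{eq:K} and \eqref{eq:L2} for $0.3<\sigma\le0.7$.

The identity \eqref{eq:L1} holds throughout $\Omega$, where none of $B$, $D$ and $1+E$ vanishes. This is property (ii). For $\sigma>1-\eta$, it follows from \eqref{eq:L1}, \eqref{eq:A2} and \eqref{eq:Upm} that
\[
L/D=B\cdot\big(1+O(H^{-9})\big)+O(H^{-9}).
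\]
Hence $L/D$, evaluated at $1+it_j+3z/\log t_j$, has the same limit as $B$ in Lemma~\ref{lem:B}(b). By Hurwitz's theorem, for every large $j$ the function $L$ has a zero of the form $1+it_j+3z_j/\log t_j$, where the sequence $z_j$ is bounded. This is property (iii).
\end{proof}

\section{Gamma factors and summation formulas}\label{sec:gamma}

In this section we deduce Theorems~\ref{thmA} and \ref{thmB} by checking condition \eqref{eq:X} for two families of gamma factors. We now assume that $n\ge15000$, and we fix $m$ so that Theorem~\ref{thm:main} holds.

\subsection{}
Let $T$ be the matrix of trace zero obtained from $\operatorname{diag}(2,2^2,\dots,2^n)$ by subtracting a scalar.

\begin{lem}\label{lem:weights}
Let $\nu_1,\dots,\nu_d$ be the eigenvalues of $T$ in a nontrivial irreducible representation $\rho$. Then for $M\ge2$ and $0<\sigma<1$,
\[
\prod_{j=1}^d(1+|t+M\nu_j|)\ge C^{-d}M^{d/4}|s+2|^{n/4}.
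\]
\end{lem}

\begin{proof}
Any two weights of $\rho$ are joined by a chain of at most $d$ weights in which consecutive terms differ by a root. The roots take the values $2^i-2^j$ on $T$, and $\sum\nu_j=0$. So the $\nu_j$ differ by integers, and $|\nu_j|\le2^nd$.

We claim that no eigenvalue has multiplicity greater than $d/2$. For generic $g\in G$, all off-diagonal entries of $T'=gTg^{-1}$ are nonzero. The complex Lie algebra generated by $T$ and $T'$ is invariant under $\operatorname{ad}T$, and the numbers $2^i-2^j$, $i\ne j$, are distinct and nonzero. It therefore contains every off-diagonal matrix unit, so it is $\mathfrak{sl}_n(\C)$. An eigenspace of $T$ of dimension greater than $d/2$ would have a nonzero vector in common with its image under $\rho(g)$. This common eigenvector of $T$ and $T'$ would span an invariant line, which is impossible.

There is at most one value $\nu$ among the $\nu_j$ with $|t+M\nu|<M/2$. By the claim, the product is thus at least $(M/2)^{d/2}$. If $|t|\le2^{n+1}Md$ this suffices, because $n\le d$ gives $|s+2|^{n/4}\le C^dM^{d/4}$. If $|t|>2^{n+1}Md$, then the product is at least $(|t|/2)^d$, while $M\le|t|$ and $|s+2|\le2|t|$.
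\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $\theta_\infty=MT$. Let $\Gamma_\xi(s)$ be the factor multiplying $L_\xi$ in \eqref{eq:Lam}, and put
\[
X_\xi=\varepsilon(\chi)^d\,\Gamma_\xi^*/\Gamma_\xi.
\]
These functions are holomorphic for $0<\sigma<1$, and $X_\xi X_\xi^*=1$. The family is symmetric, since $\varepsilon(\bar\chi)=\overline{\varepsilon(\chi)}$ and the eigenvalues of $T$ in $\bar\rho$ are $-\nu_j$. By Stirling's formula,
\[
|X_\xi(s)|\le C^d\Big(r^d\prod_{j=1}^d(1+|t+M\nu_j|)\Big)^{1/2-\sigma},\qquad1/4<\sigma<3/4.
\]
For $\sigma>2/3$, Lemma~\ref{lem:weights} bounds this by $(CM^{-1/24})^d(r|s+2|)^{-n/24}$. Since $n/24\ge600$, condition \eqref{eq:X} holds for all $\xi$ once $CM^{-1/24}\le e^{-600m}$.

Theorem~\ref{thm:main} now gives matrices $\theta_p$ for which (ii) and (iii) hold. The function $\Lambda_\xi=\Gamma_\xi L_\xi$ is holomorphic for $\sigma>0.3$, and by \eqref{eq:FE} it satisfies $\Lambda_\xi=\varepsilon(\chi)^d\Lambda_\xi^*$ near the critical line. So it extends to an entire function. It is bounded in vertical strips, because $\Gamma_\xi$ decays exponentially in $t$ and $L_\xi$ has polynomial growth. Finally $\Lambda_\xi^*(s)=\Lambda_{\bar\xi}(1-s)$, which gives (i).
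\end{proof}

\subsection{}
For the second theorem we use the Fourier transform $\widehat\varphi(y)=\int\varphi(x)e^{-2\pi i\langle x,y\rangle}dx$, and we identify a radial function with its profile. The passage from odd dimensions to distributions on the line is the one behind Guinand's formula \cite{Gui59} and its extension in \cite{LR21b}.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Put
\[
\Gamma_\xi(s)=(Mr/\pi)^{ds/2}\,\Gamma(ds/2),\qquad X_\xi=\Gamma_\xi^*/\Gamma_\xi.
\]
Let $2/3<\sigma<3/4$. The horizontal segment from $d(1-\bar s)/2$ to $ds/2$ has length at least $d/6$, and on it $\Re(\Gamma'/\Gamma)(z)\ge\log|z|-1\ge\log|s+2|$. Hence for large $M$,
\[
|X_\xi(s)|\le(Mr|s+2|/\pi)^{-d/6}\le H_\xi(s)^{-600}.
\]
The other assumptions of Theorem~\ref{thm:main} are clear. As before we obtain matrices $\theta_p$ such that (ii) and (iii) hold, and $\Gamma_\xi L_\xi$ is entire, decays exponentially in vertical strips and equals $(\Gamma_\xi L_\xi)^*$.

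Let $\Theta(\tau)=\sum a(l)e^{-\pi\tau\lambda_l^2}$ for $\tau>0$. Then
\[
\int_0^\infty\Theta(\tau)\,\tau^{ds/2}\,\frac{d\tau}\tau=\Gamma_\xi(s)L_\xi(s),\qquad\sigma>1,
\]
so Mellin inversion and the functional equation yield
\begin{equation}\label{eq:theta}
\Theta(\tau)=\tau^{-d/2}\,\overline{\Theta(1/\tau)}.
\end{equation}
This is \eqref{eq:sum} for the Gaussians $e^{-\pi\tau|x|^2}$. They span a dense subspace of the radial Schwartz functions, and $a(l)$ has polynomial growth, so \eqref{eq:sum} holds in general.

Now let $d=2k+1$ and $\alpha=\sum a(l)(\delta_{\lambda_l}+\delta_{-\lambda_l})$. The operator $P=-\frac1{2\pi x}\frac d{dx}$ acts continuously on the even Schwartz functions on $\R$, and it multiplies $e^{-\pi\tau x^2}$ by $\tau$. By \eqref{eq:theta} we have
\[
\widehat\alpha(\varphi)=2\sum_{l=1}^\infty\overline{a(l)}\,(P^k\varphi)(\lambda_l)
\]
for these Gaussians, and hence for every even Schwartz function $\varphi$. Since $\widehat\alpha$ is even, it is supported on the locally finite set $\{\pm\lambda_l\}$.
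\end{proof}

\section{Remarks}\label{sec:rem}

\subsection{}
Theorem~\ref{thm:qrh} enters only through Lemma~\ref{lem:primes}, and it is also a consequence of the Riemann hypothesis for Dirichlet $L$-functions. So one conclusion does not depend on \cite{OAI26a}, \cite{OAI26b}: it is false that every family \eqref{eq:L} with property (i) satisfies the Riemann hypothesis. Indeed, the case $n=1$ of that statement is the Riemann hypothesis for Dirichlet $L$-functions, and our proof then gives a counterexample for large $n$.

\subsection{}
Theorem~\ref{thmA} says nothing about the zeros of automorphic $L$-functions. The construction works for every large real $M$, while there are only countably many Hecke--Maass cusp forms for $SL_n(\Z)$. What it shows is that a proof of a zero-free strip for these forms, valid for all $n$, must use more than the Euler products, the Ramanujan bound and the functional equations (i).

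\subsection{}
We have not tried to make $n$ small. Some restriction is to be expected, since for $n=2,3$ the converse theorems of \cite{JL70} and \cite{JPSS79} show that (i) forces automorphy. A heuristic count suggests that the equations (i) impose about $N^{4/n}$ conditions on the matrices $\theta_p$ with $p\le N$. This leads to the following question.

\emph{Does Theorem~\ref{thmA} hold for every $n\ge5$, perhaps with another constant in {\rm(ii)}?}

\end{document}
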